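\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\bbP}{{\mathbb{P}}}
\newcommand{\bbE}{{\mathbb{E}}}
\newcommand{\calS}{{\mathcal{S}}}
\newcommand{\calW}{{\mathcal{W}}}
\newcommand{\calI}{{\mathcal{I}}}
\newcommand{\dott}{\,\cdot\,}
\newcommand{\lb}{\label}
\newcommand{\f}{\frac}
\newcommand{\veps}{\varepsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\ext}{ext}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title[Burgers Equation with an Ergodic Force]{Approach to Equilibrium for the
Planar Burgers Equation with an Ergodic Force}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the viscous Burgers equation in the plane, forced by an arbitrary bounded
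Lipschitz ergodic potential, we find all mean velocities that admit an
equilibrium: they are the extreme points of the sublevel sets of the effective
Hamiltonian. If the mean velocity is not zero, the equilibrium is unique and
attracts, in spatial mean, all initial data with that mean velocity. The proof
rests on an area formula for a planar analog of Weyl's interval, which also
identifies the minimal positive solutions of the associated Schr\"odinger
equation. Uniqueness can fail in three dimensions.
\end{abstract}
\maketitle

\section{Introduction} \lb{s1}

Our subject is the behavior as $t\to\infty$ of gradient solutions of
\begin{equation} \lb{1.1}
\f{\partial u}{\partial t} + (u\cdot\nabla)u = \f12\,\Delta u + \nabla V(x),
\qquad u(\dott,0)=\nabla\psi_0, \quad x\in\bbR^\nu,
\end{equation}
when $V$ is not periodic. There are two standing hypotheses:

\smallskip
(i) $V$ is {\it ergodic}. That is, its law $\bbP$ is a translation invariant
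ergodic measure on the space $X$ of functions whose sup norm and Lipschitz
constant are at most some fixed $M$.

(ii) $\psi_0$ is continuous and, for some $p\in\bbR^\nu$,
\begin{equation} \lb{1.2}
\psi_0(x)=p\cdot x+o(\abs{x}) \qquad\text{as } \abs{x}\to\infty.
\end{equation}

Hypothesis (i) covers periodic, quasiperiodic and almost periodic potentials of
any size (take Haar measure on the hull), as well as bounded random potentials
with arbitrary correlations. A gradient field whose potential obeys \eqref{1.2}
is said to have {\it mean velocity} $p$. A {\it steady state} is a time
independent gradient solution of \eqref{1.1}.

Let $H=-\f12\Delta+V$. By the solution of \eqref{1.1} we mean the one given by
the Cole-Hopf formula
\begin{equation} \lb{1.3}
u=-\nabla\log\varphi, \qquad \varphi(\dott,t)=e^{-tH}e^{-\psi_0}.
\end{equation}
Let $k_t(x,y)$ be the kernel of $e^{-tH}$. The homogenization theorem of
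Lions-Souganidis \cite{LS} and Kosygina-Rezakhanlou-Varadhan \cite{KRV} (see
also \cite{AT}) provides a nonrandom convex function $\Lambda$, the effective
Hamiltonian, so that for each $p$ and $R$, almost surely,
\begin{equation} \lb{1.4}
\lim_{t\to\infty}\,\sup_{\abs{x}\le Rt}\,\biggl|\f1t\log\int k_t(x,y)\,
e^{-p\cdot(y-x)}\,d^\nu y-\Lambda(p)\biggr|=0.
\end{equation}
Since $\abs{\Lambda(p)-\f12\abs{p}^2}\le M$, the sets
\[
K_\lambda=\{q\mid\Lambda(q)\le\lambda\}
\]
are compact and convex. Call $p$ {\it extremal} if it is an extreme point of
$K_{\Lambda(p)}$. Our main result is:

\begin{theorem} \lb{T1.1}
Let $\nu=2$, let $V$ be ergodic, and let $p\neq0$.

{\rm(a)} If $p$ is extremal, then for a.e.\ $V$ there is exactly one steady
state $u_p$ with mean velocity $p$, and for every $\psi_0$ obeying \eqref{1.2}
and every $R$,
\begin{equation} \lb{1.5}
\lim_{t\to\infty}\,t^{-\nu}\int_{\abs{x}\le Rt}\abs{u(x,t)-u_p(x)}\,d^\nu x=0.
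\end{equation}
If $\psi_0-p\cdot x$ is bounded, then in addition
\begin{equation} \lb{1.6}
\sup_{\abs{x}\le R}\,\abs{u(x,t)-u_p(x)}\to0 \qquad\text{in probability}.
\end{equation}

{\rm(b)} If $p$ is not extremal, then for a.e.\ $V$ there is no steady state
with mean velocity $p$, and for $\psi_0=p\cdot x$, the velocity $u(0,t)$ does
not converge in probability.
\end{theorem}

\noindent{\it Remarks.} 1. If $\bbP$ is rotation invariant, the $K_\lambda$ are
discs, so there is a threshold $p_c\ge0$ with (a) for $\abs{p}\ge p_c$ and (b)
for $\abs{p}<p_c$.

\smallskip
2. One-dimensional problems are included, as those where $V$ and $\psi_0$ do
not depend on $x_2$.

\smallskip
3. We obtain no rate in \eqref{1.5}, and we do not claim convergence uniformly
in $x$.

\medskip
Mean velocity zero is special. We will see that $\Lambda$ is even, so
$\Lambda(0)$ is its minimum. Call a positive solution of
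$(H+\Lambda(0))\Omega=0$ a {\it ground state}.

\begin{theorem} \lb{T1.2}
Let $\nu=2$ and let $V$ be ergodic. Exactly one of the following holds.

{\rm(a)} $K_{\Lambda(0)}\neq\{0\}$. Then the conclusions of
Theorem~\ref{T1.1}{\rm(b)} hold for $p=0$.

{\rm(b)} For a.e.\ $V$, the ground state $\Omega$ is unique up to a factor.
Then, for a.e.\ $V$ and every $\psi_0=o(\abs{x})$,
$u(\dott,t)\to-\nabla\log\Omega$ locally uniformly.

{\rm(c)} $K_{\Lambda(0)}=\{0\}$ and, for a.e.\ $V$, the ground states form a
two-dimensional cone.

Case {\rm(c)} does occur. As a consequence, Theorem~\ref{T1.1}{\rm(a)} is false
in every dimension $\nu\ge3$.
\end{theorem}

The study of \eqref{1.1} with periodic and quasiperiodic forces goes back to
Sinai \cite{Sin1,Sin2}; see also \cite{KK}. Kirsch and Simon \cite{KS} proved
uniform convergence for all bounded $\psi_0$, in any dimension, provided $H$
has a ground state bounded above and below. That hypothesis holds for periodic
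$V$ and for certain quasiperiodic $V$ \cite{Ko}. For general ergodic $V$, the
closest result we know is due to Cardaliaguet and Souganidis \cite{CS}, who
construct steady states (correctors) at extreme points, in any dimension. The
existence assertion in Theorem~\ref{T1.1}(a) is essentially theirs. The
uniqueness, the convergence and the converse (b) are what we add. That
$\Lambda$ can be constant near $0$ is familiar from Sznitman's work on Poisson
potentials \cite{Sz}. For forces that decorrelate in time, the corresponding
question is the one force--one solution problem of \cite{BK}. There uniqueness
is known on the line \cite{BL,DGR,Li}, by arguments that use the order of
$\bbR$ and the renewal of the force.

The method of \cite{KS} is to divide $\varphi$ by the ground state and use
regularity theory for the resulting uniformly parabolic equation. For ergodic
$V$, the best one can expect is $\Omega(x)=e^{-p\cdot x+o(\abs{x})}$, and
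uniform parabolicity is lost. We will instead look at all steady states at once.
They are the fields $u=-\nabla\log\Omega$, where
\begin{equation} \lb{1.7}
(H+\lambda)\Omega=0, \qquad \Omega>0,
\end{equation}
for some constant $\lambda$, which we call the {\it level}. We say $u$ is
{\it minimal} if every solution of \eqref{1.7} lying below $\Omega$ is a
multiple of $\Omega$. Define the {\it Weyl set}
\begin{equation} \lb{1.8}
\calW_\lambda(x)=\{u(x)\mid u\text{ is a steady state of level }\lambda\}.
\end{equation}
When $\nu=1$, this is the interval whose endpoints are given by the two Weyl
solutions, and its mean length is twice the Lyapunov exponent \cite{JM}.

Two facts drive the proof. First, in the plane, the minimal steady states are
in one-to-one correspondence with the extreme points of $\calW_\lambda(x)$, at
every $x$. So any three of them span a triangle that never degenerates. Second,
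the signed area of this triangle is a Jacobian, so its average is the signed
area spanned by the mean velocities. These facts lead to the following theorem,
in which $\abs{\dott}$ denotes area.

\begin{theorem} \lb{T1.3}
Let $\nu=2$, let $V$ be ergodic, and let $\lambda\ge\Lambda(0)$. Then
\begin{equation} \lb{1.9}
\bbE\,\abs{\calW_\lambda(0)}=\abs{K_\lambda}.
\end{equation}
For a.e.\ $V$, every minimal steady state of level $\lambda$ has a mean
velocity, this mean velocity is an extreme point of $K_\lambda$, and every
extreme point arises from one or two minimal steady states. If
$K_\lambda\ne\{0\}$, each fixed extreme point almost surely arises from exactly
one.
\end{theorem}

For periodic $V$, the minimal solutions were found by Agmon \cite{Ag}. The
second half of Theorem~\ref{T1.3} has a zero temperature relative in the work
of Ahlberg and Hoffman \cite{AH} on planar first-passage percolation. The use
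of nodal domains to show that a Jacobian does not vanish goes back to the
Rad\'o-Kneser-Choquet theorem, and was brought into periodic homogenization by
Alessandrini and Nesi \cite{AN}. Producing stationary objects by averaging over
translations is a device we take from \cite{DH,CS}.

Section~\ref{s2}, which is valid for all $\nu$, reduces convergence to the
uniqueness of steady states. Section~\ref{s3} contains the planar geometry. We
prove \eqref{1.9} in Section~\ref{s4} and deduce the three theorems in
Section~\ref{s5}, except for the example of case (c), which is in
Section~\ref{s6}.

\bigskip
\section{Reduction to Uniqueness of Steady States} \lb{s2}

Spaces of functions carry the topology of locally uniform convergence, and
$T_x$ is translation by $x$. If $g_t$ is the free heat kernel, then
\begin{equation} \lb{2.1}
e^{-Mt}g_t(x-y)\le k_t(x,y)\le e^{Mt}g_t(x-y).
\end{equation}
So, for $p$ in a bounded set, \eqref{1.4} is unaffected if we integrate only
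over $\abs{y-x}\le R't$ with $R'$ large. It follows that for a.e.\ $V$,
\eqref{1.4} holds for all $p$ and $R$ simultaneously. We consider only such
$V$. For the same reason, \eqref{1.2} implies
\begin{equation} \lb{2.2}
\log\varphi(x,t)=t\Lambda(p)-p\cdot x+o(t) \qquad\text{uniformly for }\abs{x}\le Rt.
\end{equation}
In particular, {\it a steady state with mean velocity $p$ has level
$\Lambda(p)$}.

Next, integrate $k_t(x,y)e^{-p\cdot(y-x)}$ over $\abs{x}\le t$,
$\abs{y}\le(R'+1)t$. Doing the $y$ integral first gives $e^{t\Lambda(p)+o(t)}$.
Since $k_t$ is symmetric, doing the $x$ integral first gives at most
$e^{t\Lambda(-p)+o(t)}$. Thus $\Lambda$ is even, and $0$ is extremal if and
only if $K_{\Lambda(0)}=\{0\}$.

Our first step is to differentiate \eqref{2.2} in $t$.

\begin{proposition} \lb{P2.1}
If \eqref{1.2} holds, then $\partial_t\log\varphi(x,t)\to\Lambda(p)$ uniformly
for $\abs{x}\le Rt$.
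\end{proposition}

\begin{proof}
Let $W=M-V$, so $0\le W\le2M$. If $b$ is Brownian motion started at $x$, the
Feynman-Kac formula gives
\[
e^{Mt}\varphi(x,t)=\sum_{n\ge0}a_n(t), \qquad
a_n(t)=\f1{n!}\,E\biggl[e^{-\psi_0(b(t))}\biggl(\int_0^tW(b(\tau))\,d\tau\biggr)^n\biggr].
\]
Clearly $\sum na_n\le2Mt\sum a_n$. Write $a_n$ as a time ordered integral of a
product of $n+1$ free kernels and scale the time variables by $t$. This shows
that, with $s=1/t$,
\[
a_n=s^{N_n}\int_0^\infty e^{-\alpha s}\,dm_n(\alpha), \qquad N_n=\f{\nu}{2}(n+1)-n,
\]
where $m_n$ is a positive measure that does not depend on $s$. The second
derivative of the logarithm of a positive mixture is at least the weighted mean
of the second derivatives of the logarithms of its components. So, for $s\le1$,
\[
\f{d^2}{ds^2}\log\sum a_n\ge-\f{\sum N_na_n}{s^2\sum a_n}\ge-\f{C}{s^3}.
\]
Hence there is a $C'$, independent of $x$, so that for $t\ge2$,
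\[
\sigma\mapsto t^{-1}\bigl[\log\varphi(x,t/\sigma)+p\cdot x\bigr]+C'/\sigma
\]
is convex on $[\f12,2]$. By \eqref{2.2}, these functions converge to
$(\Lambda(p)+C')/\sigma$, uniformly for $\abs{x}\le Rt$. By convexity, their
derivatives at $\sigma=1$ converge uniformly too.
\end{proof}

Thus $\varphi(\dott,t)$ is a positive solution of
\begin{equation} \lb{2.3}
(H+\Lambda(p)+\eta_t)\varphi=0, \qquad \sup_{\abs{x}\le Rt}\abs{\eta_t(x)}\to0
\quad\text{for every }R.
\end{equation}
By Harnack's inequality and interior elliptic estimates, for large $t$ the
fields $u(\dott,t)$ are uniformly bounded and uniformly H\"older continuous on
$\abs{x}\le Rt$. Moreover, if $t_n\to\infty$, $\abs{x_n}\le Rt_n$ and
$(T_{x_n}V,T_{x_n}u(\dott,t_n))\to(V',u')$, then $u'$ is a steady state of
level $\Lambda(p)$ for $V'$.

Now fix $\lambda\ge\Lambda(0)$, write $K=K_\lambda$, and let $\calS(V)$ be the
set of steady states of level $\lambda$. For $u\in\calS(V)$, let $\psi$ be the
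potential with $\psi(0)=0$ and let $\Omega=e^{-\psi}$. The same elliptic
estimates show that $u$ is $C^1$, that
\begin{equation} \lb{2.4}
\abs{u}\le C_0=C_0(M,\lambda),
\end{equation}
and that $Z=\{(V,u)\mid V\in X,\ u\in\calS(V)\}$ is compact.

If $u_n\in\calS(V)$ and $r_n\to\infty$, the functions $\psi_n(r_nx)/r_n$ have
limit points $\Psi$, by \eqref{2.4}. We call these {\it blow-downs}.

\begin{lemma} \lb{L2.2}
Every blow-down obeys $\nabla\Psi\in K$ a.e.
\end{lemma}

\begin{proof}
Let $\Psi$ be differentiable at $\xi$ with gradient $q$, and let $\veps>0$. Put
$x=r_n\xi$ and $t=\delta r_n$. If $\delta$ is small and then $n$ is large,
\[
\psi_n(y)\le\psi_n(x)+q\cdot(y-x)+\veps t \qquad\text{for }\abs{y-x}\le R't.
\]
Since $\Omega_n$ grows at most exponentially,
$e^{-tH}\Omega_n=e^{\lambda t}\Omega_n$. Therefore
\[
e^{\lambda t}\ge e^{-\veps t}\int_{\abs{y-x}\le R't}k_t(x,y)\,e^{-q\cdot(y-x)}\,d^\nu y,
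\]
and \eqref{1.4} gives $\lambda\ge\Lambda(q)-\veps$.
\end{proof}

By an {\it invariant law} we mean a translation invariant probability measure
$\mu$ on $Z$ whose first marginal is $\bbP$. Its {\it barycenter} is
$\int u(0)\,d\mu$. Let $\calI$ be the invariant $\sigma$-algebra and put
$\bar u=\bbE_\mu[u(0)\mid\calI]$. By the ergodic theorem, almost surely
$u(r\dott)\to\bar u$ weakly as $r\to\infty$. With \eqref{2.4}, this says that
$u$ has mean velocity $\bar u$. By Lemma~\ref{L2.2}, $\bar u\in K$. We
conclude:

\begin{lemma} \lb{L2.3}
If the barycenter of an invariant law $\mu$ is an extreme point $p$ of $K$,
then $\mu$-almost surely $u$ has mean velocity $p$.
\end{lemma}

\begin{theorem} \lb{T2.4}
Let $\lambda=\Lambda(p)$.

{\rm(a)} There is an invariant law with barycenter $p$.

{\rm(b)} Suppose $p$ is extremal and a.e.\ $V$ has at most one steady state
with mean velocity $p$. Then a.e.\ $V$ has exactly one, $u_p$, and
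\eqref{1.5}, \eqref{1.6} hold.

{\rm(c)} If $u(0,t)$ converges in probability when $\psi_0=p\cdot x$, then
a.e.\ $V$ has a steady state with mean velocity $p$.
\end{theorem}

\begin{proof}
(a) For a.e.\ $V$, the translates $T_xV$, $\abs{x}\le r$, become
equidistributed according to $\bbP$ as $r\to\infty$. Fix such a $V$ and any
$\psi_0$ obeying \eqref{1.2}. Let $\mu_t$ be the law of
$(T_xV,T_xu(\dott,t))$ when $x$ is uniform in $\{\abs{x}\le Rt\}$. By the
remarks after \eqref{2.3}, every sequence $t_n\to\infty$ has a subsequence
along which $\mu_t$ converges to a measure $\mu$ on $Z$. This $\mu$ is an
invariant law. By \eqref{2.2} and the divergence theorem, the average of
$u(\dott,t)$ over $\{\abs{x}\le Rt\}$ tends to $p$. So $\mu$ has barycenter $p$.

(b) By Lemma~\ref{L2.3}, $u_p$ exists for a.e.\ $V$, and every $\mu$ obtained
in (a) is the law of $(V,u_p)$. So $u_p$ is a measurable function of $V$, and
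by uniqueness $u_p(x;V)=u_p(0;T_xV)$. Choose continuous $F_j\colon X\to\bbR^\nu$
with $\delta_j\equiv\bbE\abs{u_p(0)-F_j(V)}\to0$. The averages over
$\{\abs{x}\le Rt\}$ of
\[
\abs{u(x,t)-F_j(T_xV)} \qquad\text{and}\qquad \abs{u_p(x)-F_j(T_xV)}
\]
both tend to $\delta_j$, the first by convergence of $\mu_t$ and the second by
the ergodic theorem. This proves \eqref{1.5}, off a null set that does not
depend on $\psi_0$.

Let $u^*$ be the solution with $\psi_0=p\cdot x$. For each $t$, the field
$u^*(\dott,t)-u_p$ is stationary, so \eqref{1.5} gives
$\bbE\min(1,\abs{u^*(x,t)-u_p(x)})\to0$ for each $x$. By equicontinuity, any
sequence of times tending to infinity has a subsequence $t_n$ along which
$u^*(\dott,t_n)\to u_p$ locally uniformly, almost surely. If
$\abs{\psi_0-p\cdot x}\le B$, then $e^{-B}\varphi^*\le\varphi\le e^B\varphi^*$
for all $t$. Hence any limit point of $u(\dott,t_n)$ is a steady state whose
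potential is within $2B$ of that of $u_p$. It has mean velocity $p$, so it is
$u_p$. This proves \eqref{1.6}.

(c) By stationarity and equicontinuity, $u^*(\dott,t)$ converges in probability
to a steady state $u_\infty$ which is a translation covariant function of $V$.
Since $\bbP$ is ergodic, $u_\infty$ has mean velocity $\bbE u_\infty(0)$. The
average of $\min(1,\abs{u^*(x,t)-u_\infty(x)})$ over $\{\abs{x}\le t\}$ tends
to zero in expectation, and so almost surely along a subsequence. On these
balls $u^*$ is eventually bounded and its average tends to $p$. So the mean
velocity of $u_\infty$ is $p$.
\end{proof}

\bigskip
\section{Minimal Steady States in the Plane} \lb{s3}

{From} now on $\nu=2$, and we write $\calW(x)=\calW_\lambda(x)$. The solutions
of \eqref{1.7} normalized by $\Omega(x)=1$ form a compact convex set whose
extreme points are the minimal solutions, and $\calW(x)$ is its image under the
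linear map $\Omega\mapsto-\nabla\Omega(x)$. So $\calW(x)$ is compact and
convex. The topology of the plane enters through the next result.

\begin{proposition} \lb{P3.1}
Let $u_1,u\in\calS(V)$ with $u_1$ minimal. If $u(x_0)=u_1(x_0)$ at one point,
then $u\equiv u_1$.
\end{proposition}

\begin{proof}
Normalize so that $\Omega(x_0)=\Omega_1(x_0)$ and let $g=1-\Omega/\Omega_1$.
Then $g<1$, $g(x_0)=0$, $\nabla g(x_0)=0$, and
\begin{equation} \lb{3.1}
\Delta g=2u_1\cdot\nabla g.
\end{equation}
Since $u_1$ is minimal, every bounded entire solution of \eqref{3.1} is
constant.

Suppose $g\not\equiv0$. By the theorem of Hartman and Wintner \cite{HW}, a
nonconstant solution of \eqref{3.1} vanishing at $x_0$ has the form
$\operatorname{Re}(az^k)+o(\abs{z}^k)$, where $z=x-x_0$ is a complex
coordinate, $a\neq0$ and $k\ge1$. Here $k\ge2$. So there are four short
segments issuing from $x_0$ on which $g$ has the signs $+,-,+,-$, in cyclic
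order. If the two positive segments lay in one component of $\{g>0\}$, there
would be a Jordan curve through $x_0$, with $g\ge0$ on it, enclosing one of the
negative segments. This contradicts the minimum principle. Thus $\{g>0\}$ has
two distinct components $D_1,D_2$.

Let $g_j$ equal $g$ on $D_j$ and $0$ elsewhere, and let $s_j=\sup g_j\in(0,1]$.
Let $h_j^R$ solve \eqref{3.1} in $\{\abs{x}<R\}$ with boundary values $g_j$. By
the maximum principle, $g_j\le h_j^R\le s_j$, and $h_j^R$ increases with $R$.
The limit is a bounded entire solution, so it is the constant $s_j$. But
$g_1g_2=0$, so $h_1^R+h_2^R\le\max(s_1,s_2)$ on the boundary and hence inside.
This gives $s_1+s_2\le\max(s_1,s_2)$, which is absurd.
\end{proof}

\begin{proposition} \lb{P3.2}
Fix $x$. Then $u\in\calS(V)$ is minimal if and only if $u(x)\in\ext\calW(x)$,
and $u\mapsto u(x)$ is a homeomorphism of the set of minimal steady states onto
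the compact set $\ext\calW(x)$.
\end{proposition}

\begin{proof}
Let $u$ be minimal. If $u(x)$ is the midpoint of $u'(x)$ and $u''(x)$, then,
normalizing at $x$, Proposition~\ref{P3.1} gives
$\Omega=\f12(\Omega'+\Omega'')$. So $u'=u''=u$, and $u(x)$ is extreme.
Conversely, the preimage of an extreme point of $\calW(x)$ is a compact face,
so it contains a minimal element. By Proposition~\ref{P3.1}, it contains
nothing else. Finally, the extreme points of a planar compact convex set form a
closed set, and a continuous bijection between compact sets is a homeomorphism.
\end{proof}

Write $v\wedge w=v_1w_2-v_2w_1$, and let
\[
A(v^1,\dots,v^N)=\tfrac12\sum_{i=1}^N v^i\wedge v^{i+1} \qquad (v^{N+1}=v^1)
\]
be the signed area of a closed polygon. Three distinct extreme points of a
convex set are not collinear. So for distinct minimal $u_1,u_2,u_3$, the
continuous function $A(u_1(x),u_2(x),u_3(x))$ never vanishes. Thus {\it the
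minimal steady states inherit from $\partial\calW(x)$ a cyclic order that does
not depend on $x$}.

On the other hand, for $\chi\in C_0^\infty$,
\begin{equation} \lb{3.2}
\int\chi\,\nabla f\wedge\nabla g\,d^2x=-\int f\,\nabla\chi\wedge\nabla g\,d^2x.
\end{equation}
Hence $A(\nabla f_1,\dots,\nabla f_N)$ converges weakly whenever the $f_i$
converge locally uniformly with bounded gradients.

\begin{proposition} \lb{P3.3}
Let $(V,u_1,u_2,u_3)$ have a translation invariant law, where $V$ has law
$\bbP$ and the $u_i\in\calS(V)$ are minimal. Let $\bar u_i$ be the mean
velocities. Then
\begin{equation} \lb{3.3}
\bbE\bigl[A(u_1(0),u_2(0),u_3(0))\bigm|\calI\bigr]=A(\bar u_1,\bar u_2,\bar u_3).
\end{equation}
Almost surely on the event that the $u_i$ are distinct, the $\bar u_i$ are not
collinear and have the same orientation as the $u_i$.
\end{proposition}

\begin{proof}
Both sides of \eqref{3.3} are the weak limit of $A(u_1(rx),u_2(rx),u_3(rx))$ as
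$r\to\infty$: the left by the ergodic theorem and the right by \eqref{3.2}.
The sign of $A(u_1(0),u_2(0),u_3(0))$ is translation invariant, so it is also
the sign of the left side of \eqref{3.3}.
\end{proof}

To use this, we need stationary steady states that are minimal.

\begin{proposition} \lb{P3.4}
For each $q\in\ext K$ there is an invariant law under which, almost surely, $u$
is minimal and has mean velocity $q$.
\end{proposition}

\begin{proof}
Extreme points of $K$ obey $\Lambda=\lambda$, so Theorem~\ref{T2.4}(a) applies
to them. In particular, $\calS(V)\ne\emptyset$ almost surely.

The set $\calW(0)$ is upper semicontinuous in $V$, and the set of extreme
points is a lower semicontinuous function of a compact convex set. So
$V\mapsto\ext\calW(0)$ is Borel for the Hausdorff metric. Let $\mathcal M$ be
the set of probability measures on $Z$, not necessarily invariant, that have
first marginal $\bbP$ and are carried by $\{u(0)\in\ext\calW(0)\}$. We claim
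that $\mathcal M$ is weakly closed. By Lusin's theorem, there is a compact
$X'\subset X$ with $\bbP(X')\ge1-\veps$ on which $\ext\calW(0)$ is continuous.
The set $\{V\in X',\ u(0)\in\ext\calW(0)\}$ is closed and has measure at least
$1-\veps$ under each member of $\mathcal M$, and so under any weak limit. This
proves the claim. Therefore the barycenters of the invariant laws in
$\mathcal M$ form a compact convex set $K'$.

Let $e$ be a unit vector and let $p\in\ext K$ maximize $e\cdot p$. Since there
is an invariant law with barycenter $p$,
\begin{equation} \lb{3.4}
\bbE\max_{u\in\calS(V)}\psi(re)\ge r\,e\cdot p \qquad\text{for all }r>0.
\end{equation}
Maximizing $\psi(re)$ means minimizing the linear functional $\Omega(re)$
subject to $\Omega(0)=1$, so the maximum is attained at a minimal $u$. Choose
such a $u$ measurably in $V$ (von Neumann's selection theorem). Let $\mu_r$ be
the law of $(T_xV,T_xu)$, where $x$ is independent of $V$ and uniform in the
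rectangle
\[
\{se+s'e^\perp\mid 0\le s\le r,\ 0\le s'\le\sqrt r\}.
\]
Then $\mu_r\in\mathcal M$, and by \eqref{3.4} and \eqref{2.4},
$\int e\cdot u(0)\,d\mu_r\ge e\cdot p-2C_0/\sqrt r$. Any limit point of $\mu_r$
as $r\to\infty$ is an invariant law in $\mathcal M$. Thus the support function
of $K'$ dominates that of $K$, so $K'\supset K$. Now apply Lemma~\ref{L2.3}.
\end{proof}

Let $D$ be a countable dense subset of $\ext K$ containing the endpoints of all
maximal segments in $\partial K$. We may include in $D$ any one prescribed
extreme point. For $q\in D$, sample $u_q$ from the law in
Proposition~\ref{P3.4}, conditionally independently given $V$. The joint law of
$(V,(u_q)_{q\in D})$ is translation invariant. By Proposition~\ref{P3.3},
almost surely {\it the map $q\mapsto u_q$ preserves cyclic order}.

\bigskip
\section{The Mean Area of the Weyl Set} \lb{s4}

In this section we prove \eqref{1.9}. If $q_1,\dots,q_n\in D$ are in
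counterclockwise order, then triangulating and using \eqref{3.3}, we get
\[
\bbE A(u_{q_1}(0),\dots,u_{q_n}(0))=A(q_1,\dots,q_n).
\]
So if $\calW^*\subset\calW(0)$ is the closed convex hull of
$\{u_q(0)\mid q\in D\}$, then
\begin{equation} \lb{4.1}
\bbE\abs{\calW^*}=\abs{K}.
\end{equation}
The upper bound on $\bbE\abs{\calW(0)}$ is harder, since it involves steady
states that need not belong to any stationary family.

If $\abs{K}>0$ and $q'\neq q''$ are in $D$, let
\[
K(q',q'')=\{v\in K\mid A(q',v,q'')\ge0\}.
\]
This cap is the convex hull of the counterclockwise arc of $\partial K$ from
$q'$ to $q''$.

\begin{lemma} \lb{L4.1}
If $\Psi$ is a blow-down of minimal steady states lying on the closed
counterclockwise arc from $u_{q'}$ to $u_{q''}$, then $\nabla\Psi\in K(q',q'')$
a.e.
\end{lemma}

\begin{proof}
The inequality $A(u_{q'}(x),u_n(x),u_{q''}(x))\ge0$ holds for all $x$ and
passes to the limit by \eqref{3.2}. Combine this with Lemma~\ref{L2.2}.
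\end{proof}

\begin{theorem} \lb{T4.2}
$\bbE\abs{\calW(0)}=\abs{K}$.
\end{theorem}

\begin{proof}
Fix a smooth radial $\chi\ge0$, supported in the unit disc, with integral one,
and let $\chi_r(x)=r^{-2}\chi(x/r)$. Fix $\veps>0$. Let $u_1,\dots,u_N$ be any
minimal steady states, in counterclockwise order. Put
\[
\tilde\psi_i=\psi_i*\chi_{\veps r}, \qquad \tilde u_i=\nabla\tilde\psi_i,
\qquad w_i=\tfrac12(u_i+\tilde u_i).
\]
For each $x$, the $u_i(x)$ are the vertices of a convex polygon in the disc of
radius $C_0$. Therefore
\begin{equation} \lb{4.2}
\sum_i\abs{u_{i+1}(x)-u_i(x)}\le2\pi C_0,
\end{equation}
and by averaging, the same holds for $\tilde u_i$ and $w_i$. Now
\[
A(u_1,\dots,u_N)-A(\tilde u_1,\dots,\tilde u_N)
=\tfrac12\sum_i\nabla(\psi_i-\tilde\psi_i)\wedge(w_{i+1}-w_{i-1}).
\]
We have $\abs{\psi_i-\tilde\psi_i}\le C_0\veps r$ and
$\int\abs{\nabla\chi_r}\le C/r$. So \eqref{3.2} and \eqref{4.2} give
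\begin{equation} \lb{4.3}
\int\chi_r\,A(u_1,\dots,u_N)\,d^2x
\le\int\chi_r\,A(\tilde u_1,\dots,\tilde u_N)\,d^2x+C\veps.
\end{equation}
What matters is that $C$ does not depend on $N$.

Suppose $\abs{K}>0$. Pick $q_1,\dots,q_n\in D$, $n\ge3$, in counterclockwise
order, so that every point of $K$ is within $\veps$ of their convex hull. Then
each cap $K(q_j,q_{j+1})$ lies in a strip of width $\veps$. There is an almost
surely finite $r_0$ with the following property: if $r\ge r_0$, $\abs{x}\le r$,
and $u$ is minimal and on the arc from $u_{q_j}$ to $u_{q_{j+1}}$, then
$(u*\chi_{\veps r})(x)$ is within $\veps$ of $K(q_j,q_{j+1})$. For otherwise we
would get a blow-down $\Psi$ and a point $\xi$ with
$(\nabla\Psi*\chi_\veps)(\xi)$ outside this convex set, contrary to
Lemma~\ref{L4.1}. Also, $u_{q_j}*\chi_{\veps r}\to q_j$ uniformly on
$\{\abs{x}\le r\}$.

Let the list $u_1,\dots,u_N$ contain all the $u_{q_j}$. The signed area of the
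polygon $(\tilde u_i(x))$ is the signed area of the polygon
$(\tilde u_{q_j}(x))$ plus those of the $n$ arcs, each closed up by its chord.
A closed polygon of length $\ell$ in a strip of width $w$ has signed area at
most $w\ell$. By \eqref{4.2}, after increasing $r_0$ in a way that does not
depend on the list,
\begin{equation} \lb{4.4}
A(\tilde u_1(x),\dots,\tilde u_N(x))\le\abs{K}+C\veps
\qquad\text{for }r\ge r_0,\ \abs{x}\le r.
\end{equation}
If $\abs{K}=0$, then \eqref{4.4} holds too, since by Lemma~\ref{L2.2} and the
same compactness argument, the whole polygon is within $\veps$ of a line.

Keep $r\ge r_0$ fixed and let the list increase to a countable dense set of
minimal steady states. By Proposition~\ref{P3.2}, $A(u_1(x),\dots,u_N(x))$
increases to $\abs{\calW(x)}$ for every $x$. So \eqref{4.3} and \eqref{4.4}
yield
\[
\int\chi_r(x)\,\abs{\calW(x)}\,d^2x\le\abs{K}+C\veps.
\]
Let $r\to\infty$, use the ergodic theorem, and let $\veps\downarrow0$. This
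gives $\bbE\abs{\calW(0)}\le\abs{K}$, and \eqref{4.1} gives the reverse
inequality.
\end{proof}

\bigskip
\section{Classification of Steady States} \lb{s5}

\begin{proof}[Proof of Theorem~\ref{T1.3}]
We have just proven \eqref{1.9}. If $\abs{K}=0$, then $\calW(0)$ is almost
surely a point or a segment, so there are one or two minimal steady states. If
$K$ is a segment $[-q,q]$ with $q\ne0$, they must be $u_q$ and $u_{-q}$. If
$K=\{0\}$, they have mean velocity $0$ by Lemma~\ref{L2.2}.

So let $\abs{K}>0$. By \eqref{4.1} and Theorem~\ref{T4.2}, the convex sets
$\calW^*\subset\calW(0)$ almost surely have the same area, which is positive.
Hence they are equal, and $\ext\calW(0)$ lies in the closure of
$\{u_q(0)\mid q\in D\}$. By Proposition~\ref{P3.2}, every minimal steady state
is a limit of some sequence $u_{q_n}$ with $q_n\in D$.

Since $q\mapsto u_q(0)$ preserves cyclic order, it has one-sided limits. By
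Proposition~\ref{P3.2} again, if $q\in\ext K$ is a limit of $D$ from one side,
then $u_{q'}$ converges to a minimal steady state as $q'\to q$ from that side.
Call it $u_{q+}$ or $u_{q-}$. We have shown that every minimal steady state is
a $u_q$ with $q\in D$, or is one of the $u_{q\pm}$.

Suppose $q\in D$. The pair $(V,u_{q\pm})$ has an invariant law with barycenter
$q$, so $u_{q\pm}$ has mean velocity $q$, by Lemma~\ref{L2.3}. Take
$q'\in D\setminus\{q\}$ and apply Proposition~\ref{P3.3} to
$(u_q,u_{q\pm},u_{q'})$. The mean velocities $q,q,q'$ are collinear, so the
three steady states are not distinct. Hence $u_{q\pm}=u_q$ almost surely. Since
$D$ is countable, this holds for all $q\in D$ at once.

Suppose $q\in\ext K\setminus D$. Then $q$ is not an endpoint of a segment in
$\partial K$, so there are $q',q''\in D$ arbitrarily close to $q$ on either
side. Both $u_{q+}$ and $u_{q-}$ lie between $u_{q'}$ and $u_{q''}$, and the
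caps $K(q',q'')$ shrink to $\{q\}$. By Lemma~\ref{L4.1}, every blow-down of
$u_{q\pm}$ is $q\cdot x$. That is, $u_{q\pm}$ has mean velocity $q$.

Thus each $q\in D$ is the mean velocity of exactly one minimal steady state,
each other extreme point is the mean velocity of one or two, and there are no
other minimal steady states. Since any given extreme point can be put in $D$,
the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.1}]
Let $u$ be a steady state with mean velocity $p$, where for the moment we allow
$p=0$. Its level is $\lambda=\Lambda(p)$. By Choquet's theorem,
$\Omega=\int\Omega'\,dm(\Omega')$ for a probability measure $m$ on the
normalized minimal solutions. For $j\in\bbZ^2\setminus\{0\}$,
\[
m\{\Omega'\mid\Omega'(j)>\abs{j}^3\,\Omega(j)\}\le\abs{j}^{-3}.
\]
By the Borel-Cantelli lemma and \eqref{2.4}, $m$-a.e.\ $\Omega'$ obeys
$\psi'(x)\ge p\cdot x-o(\abs{x})$. By Theorem~\ref{T1.3}, $\nabla\psi'$ has a
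mean velocity, which must then be $p$. So $p$ is an extreme point of
$K_\lambda$. Together with Theorem~\ref{T2.4}(c), this proves (b), including
the case $p=0$.

If $p\ne0$ is extremal, Theorem~\ref{T1.3} says that almost surely only one
minimal steady state has mean velocity $p$. So $m$ is the point mass there, and
$u$ is unique. Theorem~\ref{T2.4}(b) now gives (a).
\end{proof}

\begin{proof}[Proof of the trichotomy in Theorem~\ref{T1.2}]
If $K_{\Lambda(0)}\neq\{0\}$, then $0$ is not extremal, and the last proof
applies. In that case there are at least two independent ground states, by
Theorem~\ref{T1.3}. If $K_{\Lambda(0)}=\{0\}$, the number of normalized minimal
ground states is one or two, and it is almost surely constant by ergodicity. By
Choquet's theorem, these possibilities are (b) and (c). In case (b),
\eqref{2.3} shows that $u(\dott,t)$ is precompact as $t\to\infty$ and that its
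only limit point is $-\nabla\log\Omega$.
\end{proof}

\bigskip
\section{A Potential with Two Ground States} \lb{s6}

It remains to construct an ergodic $V$ on $\bbR^2$ for which $H\Omega=0$ has
two independent positive solutions with $\log\Omega=o(\abs{x})$. Such a $V$
falls under neither (a) nor (b) of Theorem~\ref{T1.2}. The idea of trapping a
Markov process on one of two interlaced trees comes from the counterexamples to
the zero-one law for random walks in random environments \cite{BZZ,He}.

Let $L_n=2^{n^2}$ and $h_n=n^4$, and let $\theta_n$ be independent and uniform
on $[0,2L_n)$. The {\it lines of order $n$} are horizontal for even $n$ and
vertical for odd $n$, and sit at the positions $\theta_n+kL_n$, $k\in\bbZ$.
Color them red for even $k$ and blue for odd $k$. From each line of order $n$,
delete the points within distance $10h_{n+1}$ of a line of order $n+1$ of the
opposite color. Let $\Gamma_n$ be what remains and $\ell_n$ be length measure
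on $\Gamma_n$. By the Borel-Cantelli lemma, almost surely, for all large $n$,
\begin{equation} \lb{6.1}
\text{no line of order $n$ comes within $100L_{n-1}$ of the origin.}
\end{equation}

Let $\chi$ be as in Section~\ref{s4} and radially nonincreasing, and let $G$ be
the kernel of $(1-\Delta)^{-1}$. Define
\[
f=1+\sum_ne^{h_n}\,\chi*\ell_n, \qquad \Omega=G*f, \qquad
V=\tfrac12(1-f/\Omega).
\]
We have $ce^{-2\abs{x}}\le G*\chi\le Ce^{-\abs{x}}$, and $\chi$,
$\abs{\nabla\chi}$ and $\abs{\nabla G*\chi}$ are all at most $C\,G*\chi$. By
\eqref{6.1}, $1\le\Omega(x)\le Ce^{h_n}$ for $\abs{x}\le L_n$ and $n$ large. So
$\Omega$ is finite and $\log\Omega=O(\log^2\abs{x})$. Moreover, $V$ is
stationary, it is bounded and Lipschitz with nonrandom constants, and
$H\Omega=0$.

Consider the Markov chain with transition kernel
\[
P(x,dy)=\Omega(x)^{-1}G(x-y)f(y)\,d^2y.
\]
If $0\le g\le1$ and $Pg=g$, then $\Omega g=G*(fg)$, so $H(\Omega g)=0$. Thus it
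suffices to find a nonconstant $g$ of this kind, since $\Omega(1+g)$ is then a
second solution.

The origin lies between a red and a blue line of each order. For large $n$, let
$c_n$ be the intersection of these red lines of orders $n$ and $n+1$, and let
$\sigma_n$ be the component of $\Gamma_n$ containing $c_n$. It is a segment
with center $c_n$ and half-length $L_{n+1}-10h_{n+1}$. By \eqref{6.1}, $c_n$
lies on $\sigma_{n+1}$, at distance at least $L_{n+1}$ from its ends. Let $N_n$
be the set of points within distance $1$ of $\sigma_n$.

\begin{lemma} \lb{L6.1}
For large $n$, the chain started anywhere in $N_n$ reaches $N_{n+1}$, without
leaving $N_n$ before that, with probability at least
$1-CL_{n+1}^2e^{-n^3/2}$.
\end{lemma}

\begin{proof}
Write $f=f_0+f_1+f_2$, where $f_0$ comes from $\sigma_n$ and $f_1$ from
$\sigma_{n+1}$. A step from $x$ can be made by choosing a type $i$ with
probability $(G*f_i)(x)/\Omega(x)$ and then using the density proportional to
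$G(x-y)f_i(y)$. Steps of type $0$ land in $N_n$ and steps of type $1$ land in
$N_{n+1}$.

For $x\in N_n$, $(G*f_0)(x)$ is comparable to $e^{h_n}$. The other components
of $\Gamma_n$ and $\Gamma_{n+1}$ are at distance at least $9h_{n+1}$ from $x$,
and by \eqref{6.1}, $\Gamma_m$ is at distance at least $L_{m-1}$ when
$m\ge n+2$. So $(G*f_2)(x)\le Ce^{h_{n-1}}$, and each step from $N_n$ has type
$2$ with probability at most $Ce^{-n^3}$.

Now consider the chain that makes only steps of type $0$. Let $s$ be the
coordinate along $\sigma_n$, measured from $c_n$, and say the chain starts with
$s\ge0$. Its step density is at most $C\,G(x-y)$. So the increment of $s$ has
second moment at least $c$, and exceeds $n^3$ in size with probability at most
$Ce^{-n^3/2}$. Since $f_0$ is even in $s$ and nonincreasing in $\abs{s}$, the
increment has mean at most $0$ while $s\ge0$. Hence, while $s\ge0$, the
quantity $(L_{n+1}-s)^2$, which is at most $4L_{n+1}^2$, increases in mean by
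at least $c$ per step. So the expected time until $s<0$ is at most
$CL_{n+1}^2$.

It follows that, except with probability $CL_{n+1}^2e^{-n^3/2}$, the original
chain makes only steps of type $0$ until it either makes a step of type $1$ or
reaches a point with $\abs{s}\le n^3$. At such a point,
$G*f_1\ge ce^{h_{n+1}-2n^3}\ge ce^{h_n+2n^3}$, so the next step has type $1$
except with probability $Ce^{-2n^3}$.
\end{proof}

Let $g(x)$ be the probability that the chain started at $x$ eventually stays in
$\bigcup N_n$, the union being over large $n$. Then $Pg=g$. The errors in
Lemma~\ref{L6.1} are summable, so $g\to1$ on $N_n$ as $n\to\infty$. The lemma
applies equally to the sets $N_n'$ built from the blue lines. These are
disjoint from $\bigcup N_n$, by \eqref{6.1} and the deletions made in defining
$\Gamma_n$. So $g\to0$ on $N_n'$, and $g$ is not constant.

Almost every ergodic component of the law of $V$ is therefore an example of
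Theorem~\ref{T1.2}(c). Finally, regard such a $V$ as a potential on
$\bbR^\nu=\bbR^2\times\bbR^{\nu-2}$, $\nu\ge3$. Its effective Hamiltonian is
$\Lambda(p')+\f12\abs{p''}^2$, and $\Lambda$ attains its minimum only at $0$.
So each $p=(0,p'')$ is extremal. The solutions
\[
\Omega(x')\,e^{-p''\cdot x''} \qquad\text{and}\qquad
\Omega(x')(1+g(x'))\,e^{-p''\cdot x''}
\]
give two different steady states with mean velocity $p$. This completes the
proof of Theorem~\ref{T1.2}.

\bigskip

\end{document}
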